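\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the fractal Weyl law for open quantum cat maps}
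\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A\in\mathrm{SL}(2,\Z)$ have trace larger than $2$, and let $U_N$ be its quantisation, a unitary matrix of size $N$. Multiplying $U_N$ by the Weyl quantisation of a smooth cut-off gives an open quantum map. The fractal Weyl law predicts that about $N^\delta$ of its eigenvalues lie outside a small fixed disc, where $2\delta$ is the dimension of the trapped set. The upper bound is due to Nonnenmacher--Sj\"ostrand--Zworski. For every such $A$ we construct openings with a fractal trapped set for which the matching lower bound holds for all large $N$. For high powers of $A$ we obtain a dense set of dimensions in $(0,2)$, together with the exact number of eigenvalues, along a set of $N$ of positive lower density.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be an area preserving map from which orbits can escape, and let $K$ be its trapped set, the set of points that escape neither in the future nor in the past. A quantisation of $T$ with Planck constant $h$ is a non-unitary operator, and its eigenvalues away from the origin play the role of scattering resonances. If $K$ is hyperbolic and has dimension $2\delta$, then about $h^{-\delta}$ squares of area $h$ are needed to cover it. The \emph{fractal Weyl law} is the conjecture that this is also the order of the number of resonances. It has its origin in an upper bound of Sj\"ostrand \cite{Sj}, and was put forward by Lu, Sridhar and Zworski \cite{LSZ} and, for maps, by Schomerus and Tworzyd{\l}o \cite{ST} and by Nonnenmacher and Zworski \cite{NZ}.

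Upper bounds with the predicted exponent are known for Schr\"odinger operators \cite{SZ}, for hyperbolic surfaces \cite{GLZ} and for open quantum maps \cite{NSZ,DJ}. Lower bounds are harder, since the operators are far from normal. Trace formulae give lower bounds with smaller exponents \cite{GZ,JN}, and Weyl asymptotics are known for certain smooth trapped sets \cite{Dy,FT}. For a fractal trapped set, the law was proved in \cite{NZ} for a model of the baker's map in which the Fourier transform is replaced by the Walsh transform. That model is a tensor product and can be diagonalised explicitly, but it is not a quantisation of the baker's map in the usual sense. The surveys \cite{No,Zw} describe the problem in more detail.

Let $A\in\mathrm{SL}(2,\Z)$ with $\tr A>2$ act on $\T^2=\R^2/\Z^2$. For each $N$, the quantum cat map $U_N$ of Hannay and Berry \cite{HB} is a unitary operator on a space $\cH_N$ of dimension $N$, and $h=1/(2\pi N)$. We call $\chi\in C^\infty(\T^2)$ an \emph{opening for $A$ with trapped set $K$} if
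\[
K=\bigcap_{j\in\Z}A^j(\supp\chi)
\]
and $\chi=1$ on a neighbourhood of $K$. The corresponding open quantum cat map is
\[
M_N=U_N\Op_N(\chi),
\]
where $\Op_N$ is the Weyl quantisation.

In this paper we prove the fractal Weyl law for several families of such maps. To our knowledge, it has been open whether the fractal upper bound is attained by any system with a fractal trapped set and a standard quantisation. Our results show that it is. They concern particular trapped sets, and we do not prove the law for every opening.

Our starting point is an observation that Hu, Persson, Wu and Zhang \cite[Section~5]{HPWZ} used for shrinking targets. By Liouville's inequality, a rectangle of small area with sides along the eigendirections of $A$ does not overlap itself on the torus, however long it is. Hence the strips that make up the preimage of a small set are far apart compared with their width. In \cite{HPWZ} this separation gives a bound on the measure of balls. Here it gives a gap in the spectrum.

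\section{Results}

We write $\cN(M,r)$ for the number of eigenvalues $z$ of $M$ with $|z|>r$, counted with algebraic multiplicity. The notation $f_N\asymp g_N$ means that $f_N/g_N$ lies between two positive constants for all large $N$. Let $\beta>1$ be the larger eigenvalue of $A$. For all trapped sets below, the Hausdorff and box dimensions agree.

\begin{theorem}\label{the:all}
Let $A\in\mathrm{SL}(2,\Z)$ with $\tr A>2$. For every large integer $m$ there are a number $r_0>0$ and a Cantor set $K\subset\T^2$ of dimension $2\delta$, where $\delta=\log3/(m\log\beta)$, with the following properties. The set $K$ is the trapped set of an opening for $A$. For every such opening and every $r\in(0,r_0]$,
\[
\cN(M_N,r)\asymp N^\delta
\]
as $N\to\infty$ through all integers.
\end{theorem}

To state the other results we need a family of horseshoes. Choose linear coordinates $(u,s)$ on $\R^2$ such that $du\wedge ds$ is the standard area form and $A(u,s)=(\beta u,\beta^{-1}s)$. We denote the coordinates of $a\in\Z^2$ by $(a_u,a_s)$, and put
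\[
\Delta=\beta-\beta^{-1},\qquad B=A^m,\qquad\Lambda=\beta^m,\qquad\eta=\Lambda^{-1}.
\]
Let $\cD\subset\Z^2$ be a set of $q\ge2$ points, called digits, and let $H$ satisfy $|a_u|,|a_s|\le H$ for all $a\in\cD$. We always assume that
\begin{equation}\label{eq:standing}
\Lambda\ge1000\,\Delta H^2 .
\end{equation}
Let $K(\cD,m)$ be the projection to $\T^2$ of the set of points
\begin{equation}\label{eq:K}
\Bigl(\,\sum_{j\ge1}\eta^j(a_j)_u,\ -\sum_{j\ge0}\eta^j(a_{-j})_s\Bigr),\qquad (a_j)\in\cD^{\Z}.
\end{equation}
By Lemma~\ref{lem:separation}, this is the trapped set of an opening for $B$, and its dimension is $2\delta$, where $\delta=\log q/\log\Lambda$. In the next two theorems, $M_N$ is the open quantum map of $B$ given by an arbitrary opening with trapped set $K(\cD,m)$.

\begin{theorem}\label{the:band}
Let $0<\delta_0<1$ and $0<\eps<1/2$. For every large $m$ there are a set $\cD$ with $|\delta-\delta_0|<\eps$ and a compact interval $I\subset(0,\infty)$ of positive length such that the following holds. If $n$ is large and $N\in\Lambda^nI$, then $M_N$ has exactly $q^n$ eigenvalues in the annulus
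\[
(1-\eps)\sqrt{q/\Lambda}\le|z|\le(1+\eps)\sqrt{q/\Lambda},
\]
and its other eigenvalues satisfy $|z|\le\eps\sqrt{q/\Lambda}$. These $N$ form a set of positive lower density, along which $\cN(M_N,r)\asymp N^\delta$ whenever $0<r<(1-\eps)\sqrt{q/\Lambda}$.
\end{theorem}

\begin{remark}
The classical escape rate from $K(\cD,m)$ is $\log(\Lambda/q)$. The resonances in the annulus therefore decay at almost exactly half the classical rate. Concentration near this rate was observed numerically in \cite{LSZ}. Dyatlov and Jin \cite{DJ} observed a similar band numerically for open baker's maps whose alphabets give complex Hadamard matrices. Our choice of digits is modelled on theirs.
\end{remark}

If the digits are fixed and $m$ is large, then no special choice is needed for most $N$. Write $e(t)=e^{2\pi it}$, and define the $q\times q$ matrix
\[
F(t)=\bigl(e(-t\,b_ua_s)\bigr)_{b,a\in\cD}.
\]

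\begin{theorem}\label{the:thin}
Let $\cD\subset\Z^2$ be any finite set with at least two points, and let $\eps>0$. For every large $m$ there are a number $r_0>0$ and a set of integers $N$ of lower density at least $1-\eps$, along which $\cN(M_N,r)\asymp N^\delta$ for every $r\in(0,r_0]$. If $\det F(t)\ne0$ for all $t>0$, then this holds along all integers.
\end{theorem}

Section~\ref{sec:counting} recalls the quantisation and gives a lemma that transfers eigenvalue counts from one operator to another. In Section~\ref{sec:upper} we replace $M_N$ by a transfer operator and prove the upper bound. Theorem~\ref{the:band} is proved in Section~\ref{sec:band}, and Theorems~\ref{the:thin} and~\ref{the:all} in Section~\ref{sec:thin}. We end with two examples.

The lower bounds are obtained as follows. Because the strips are separated, $M_N$ can be replaced by a transfer operator acting on holomorphic functions on $q^n\asymp N^\delta$ small discs. This operator is a unitary operator followed by $q^{n-1}$ copies of a single block. On functions that are constant on each disc, the leading part of the block is the matrix $F(N\Lambda^{-n})$. We show that these $q^n$ directions dominate all others. This gives a circle on which the resolvent is bounded and outside which there are exactly $q^n$ eigenvalues.

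\section{Quantisation and counting of eigenvalues}\label{sec:counting}

The operators below depend on $N$, which runs through an infinite set of integers. A family is \emph{tempered} if its norm is $O(N^C)$ for some $C$, and \emph{negligible} if its norm is $O(N^{-C})$ for every $C$. We write $\equiv$ for equality up to a negligible family.

We recall the quantisation of $B=A^m$, $m\ge1$, from \cite{BD} and \cite[Section~2]{DJe}. The Weyl quantisation on $\R^2$, with $h=1/(2\pi N)$, is covariant under linear symplectic maps. We may therefore let it act on functions of $u$, with $s$ as the momentum. Then $B$ is quantised by $\widehat Bf(u)=\eta^{1/2}f(\eta u)$. One chooses a representation of $\Z^2$ of the form
\[
\tau_\gamma f(u)=c(\gamma)\,e(N\gamma_su)f(u-\gamma_u),\qquad|c(\gamma)|=1,
\]
such that $\widehat B\tau_\gamma=\tau_{B\gamma}\widehat B$. Such a choice exists for every $N$, and our estimates do not depend on it. We use the following facts.
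\begin{itemize}
\item The space $\cH_N$ consists of the tempered distributions fixed by all $\tau_\gamma$. The operators $U_N$ and $\Op_N(\chi)$ are the restrictions to $\cH_N$ of $\widehat B$ and of the Weyl quantisation of $\chi$.
\item The map $\Sigma=\sum_\gamma\tau_\gamma\colon\mathscr S(\R)\to\cH_N$ is adjoint to the inclusion $\cH_N\subset\mathscr S'(\R)$. It is tempered with respect to a fixed Schwartz seminorm, and $U_N\Sigma=\Sigma\widehat B$.
\item Call a bounded family in $C^\infty(\T^2)$ a \emph{symbol}. If $\chi$ is a symbol, then $\Op_N(\chi)$ is uniformly bounded and $U_N^{-1}\Op_N(\chi)U_N=\Op_N(\chi\circ B)$.
\item A product of such operators is the quantisation of a symbol, which is given to all orders by the Moyal expansion. In particular, the product is negligible if the symbols of the factors are negligible outside compact sets with empty intersection.
\end{itemize}

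The next definition is an approximate form of the shift equivalence of Williams \cite{Wi}. Let $M$ and $L$ be uniformly bounded families of compact operators on Hilbert spaces. We write $M\sim L$ if there are tempered operators $J$, $R$ and integers $1\le\ell=O(\log N)$ such that
\[
MJ\equiv JL,\qquad RM\equiv LR,\qquad JR\equiv M^\ell,\qquad RJ\equiv L^\ell .
\]
Powers of order $k=O(\log N)$ are tempered, so $M^kJ\equiv JL^k$ and $RM^k\equiv L^kR$ for such $k$. By composing the maps $J$ and the maps $R$, we see that $\sim$ is an equivalence relation. We denote singular values by $s_1\ge s_2\ge\cdots$.

\begin{lemma}\label{lem:count}
Suppose that $M\sim L$.
\begin{enumerate}
\item[(a)] Let $r_N$ lie in a compact subset of $(0,\infty)$, and suppose that $(z-L)^{-1}$ is tempered, uniformly on $|z|=r_N$. Then, for large $N$, the operator $M$ has no eigenvalue on this circle and $\cN(M,r_N)=\cN(L,r_N)$.
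\item[(b)] Suppose that $s_j(L)\le C_0e^{-j/k_N}$ for all $j$, where $k_N\ge1$. Then $\cN(M,r)=O(k_N)$ for every $r>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) On the circle we have
\[
(z-M)\Bigl(\sum_{j=0}^{\ell-1}z^{-j-1}M^j+z^{-\ell}J(z-L)^{-1}R\Bigr)\equiv1 .
\]
Since $M$ is compact, $z-M$ is invertible for large $N$, with a tempered inverse. It follows that $(z-M)^{-1}J\equiv J(z-L)^{-1}$. Put
\[
\Pi_M=1-\frac1{2\pi i}\oint(z-M)^{-1}dz,\qquad
Y=-\frac1{2\pi i}\oint z^{-\ell}(z-M)^{-1}dz,
\]
where we integrate over the circle, and define $\Pi_L$ in the same way. These operators are tempered. Moreover, $\Pi_M$ is the spectral projection for the exterior of the circle, $M^\ell Y=\Pi_M$ and $\Pi_MJ\equiv J\Pi_L$. Hence
\[
\Pi_M=\Pi_MM^\ell Y\equiv\Pi_MJRY\equiv J\Pi_LRY .
\]
For large $N$, the last operator is therefore injective on the range of $\Pi_M$, so $\rank\Pi_M\le\rank\Pi_L$. The opposite inequality follows by symmetry.

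(b) For compact operators $Z$ and $Z'$, with the eigenvalues $z_i$ of $Z$ in order of decreasing modulus, the inequalities of Weyl and Horn \cite[Chapter~1]{Si} state that
\[
\prod_{i\le j}|z_i|\le\prod_{i\le j}s_i(Z),\qquad
\prod_{i\le j}s_i(ZZ')\le\prod_{i\le j}s_i(Z)s_i(Z').
\]
Let $p=\lceil\log N\rceil$ and $j=\lceil\kappa k_N\rceil$, where $\kappa$ is fixed. Horn's inequality gives $s_j(L^p)\le(C_0e^{-\kappa/2})^p$. Since $M^{p+\ell}\equiv JL^pR$, we get $s_j(M^{p+\ell})\le N^{C-\kappa/2}$ for large $N$. If $\cN(M,r)\ge2j$, then Weyl's inequality for the first $2j$ eigenvalues gives
\[
r^{2(p+\ell)}\le\|M^{p+\ell}\|\,s_j(M^{p+\ell})\le N^{C'-\kappa/2}.
\]
The constants $C$ and $C'$ do not depend on $\kappa$, and $p+\ell=O(\log N)$. This is impossible if $\kappa$ is large in terms of $r$.
\end{proof}

We say that a symbol $\chi$ \emph{isolates} a compact set $K$ if $\chi-1$ is negligible on a neighbourhood of $K$, and $\chi$ is negligible outside a compact set $Z$ with $\bigcap_jB^jZ=K$. The next lemma allows us to change the cut-off. A result of the same kind for baker's maps is in \cite{DJ}.

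\begin{lemma}\label{lem:cutoff}
If $\chi_1$ and $\chi_2$ isolate $K$, then $U_N\Op_N(\chi_1)\sim U_N\Op_N(\chi_2)$.
\end{lemma}

\begin{proof}
Call the two operators $L_1$ and $L_2$, and the compact sets $Z_1$ and $Z_2$. The product $\chi_1\chi_2$ also isolates $K$, so by transitivity we may assume that $Z_2\subset Z_1$. Let $O$ be an open neighbourhood of $K$ on which $\chi_1-\chi_2$ is negligible. By compactness there is a $k\ge1$ with $\bigcap_{|j|\le k}B^jZ_1\subset O$.

Consider a product of $2k+1$ factors, each equal to $L_1$ or $L_2$, and replace the middle factor by $L_1-L_2$. After moving the powers of $U_N$ to the outside, we get a product of quantised symbols. These are negligible outside the sets $Z_1\setminus O$ and $B^{-j}Z_1$, $0<|j|\le k$, which have empty intersection. The product is therefore negligible.

Thus a factor with at least $k$ factors on each side can be changed from $L_1$ to $L_2$ with a negligible error. The four relations follow, with $J=L_1^kL_2^k$, $R=L_2^kL_1^k$ and $\ell=4k$.
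\end{proof}

\section{The upper bound}\label{sec:upper}

We begin with the geometry of the strips. Let $\omega(a,b)=a_ub_s-a_sb_u$ be the standard symplectic form, which takes integer values on $\Z^2$. A direct computation gives
\begin{equation}\label{eq:bilinear}
\Delta\,a_ub_s=\omega(Aa,b)-\beta^{-1}\omega(a,b).
\end{equation}
Since $A$ has no rational eigenvector, we obtain Liouville's inequality in the form
\begin{equation}\label{eq:liouville}
\Delta\,\gamma_u\gamma_s\in\Z\setminus\{0\}\qquad\text{for }\gamma\in\Z^2\setminus\{0\}.
\end{equation}

From now on we use the coordinates $x=u/(H\eta)$ and $y=s/H$, and we write $(\gamma_x,\gamma_y)$ for the coordinates of a lattice vector. For $a\in\cD$ we define $x_a=a_u/H$ and $y_a=-a_s/H$, which lie in $[-1,1]$. The map $z\mapsto Bz-a$ is then
\begin{equation}\label{eq:branch}
(x,y)\mapsto\bigl(\Lambda(x-x_a),\ y_a+\eta y\bigr).
\end{equation}
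The set \eqref{eq:K} is $X\times Y$, where $X$ and $Y$ are the attractors of the maps $x\mapsto x_a+\eta x$ and $y\mapsto y_a+\eta y$. Let $V$ be the union of the strips
\[
V_a=\{\,|x-x_a|\le4\eta,\ |y|\le4\,\},\qquad a\in\cD .
\]
The first two parts of the next lemma are the separation argument of \cite{HPWZ}.

\begin{lemma}\label{lem:separation}
Assume \eqref{eq:standing}.
\begin{enumerate}
\item[(i)] Every $\gamma\in\Z^2\setminus\{0\}$ satisfies $|\gamma_x\gamma_y|\ge1000$. Hence the rectangle $|x|,|y|\le4$ projects injectively to $\T^2$.
\item[(ii)] For distinct digits $a$ and $b$, both $|x_a-x_b|$ and $|y_a-y_b|$ are at least $500\eta$.
\item[(iii)] The set $K(\cD,m)$ has dimension $2\delta$, and it is the largest $B$-invariant subset of the projection of $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:liouville} we have $|\gamma_x\gamma_y|\ge\Lambda/(\Delta H^2)$, which gives (i). Similarly,
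\[
|x_a-x_b|\,|y_a-y_b|\ge\frac1{\Delta H^2}\ge1000\eta .
\]
Each factor is at most $2$, so (ii) follows.

By (ii), the sets $X$ and $Y$ are self-similar with disjoint pieces, and $X\times Y$ has dimension $2\delta$. The map \eqref{eq:branch} sends $V_a$ into the rectangle in (i). An orbit in the projection of $V$ therefore lifts to points $z_j\in V_{a_j}$ with $z_{j+1}=Bz_j-a_j$. Iterating \eqref{eq:branch} in both directions gives $z_0\in X\times Y$. Conversely, $K(\cD,m)$ is invariant, and $X\times Y$ lies in the interior of $V$.
\end{proof}

Put $\nu=2\pi NH^2\eta$, so that $e(Nsu)=e^{i\nu yx}$. On functions of $x$, define
\[
\cT f(x)=\sum_{a\in\cD}\tau_{-a}\widehat Bf(x)=\eta^{1/2}\sum_{a\in\cD}c_ae^{i\nu y_ax}f(x_a+\eta x),
\]
where the numbers $c_a$ depend on $N$ and have modulus $1$. Operators of this type were studied in \cite{AFW}. Following Guillop\'e, Lin and Zworski \cite{GLZ}, we let $\cT$ act on holomorphic functions on discs of size comparable to $1/N$.

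For each $N$, choose an integer $n$ such that $t=N\eta^n$ stays in a compact subset of $(0,\infty)$, and put
\[
\theta=\nu\eta^{n-1}=2\pi H^2t .
\]
Choose also a radius $\varrho$, which may depend on $N$, such that
\begin{equation}\label{eq:radius}
\varrho\ge5,\qquad2\eta\varrho<\min_{a\ne b}|x_a-x_b| .
\end{equation}
Then $\eta\varrho\le1$. By Lemma~\ref{lem:separation}, the value $\varrho=5$ is always allowed.

For $w\in\cD^n$ put $x_w=\sum_{j=1}^n\eta^{j-1}x_{w_j}$. The discs with centres $x_w$ and radius $\varrho\eta^n$ are disjoint. Their union $\Omega$ is mapped into itself by each map $x\mapsto x_a+\eta x$. Let $\cO_\varrho$ be the Hardy space of the disc $|x|<\varrho$, in which the functions $(x/\varrho)^j$ form an orthonormal basis. We identify a function $f$ on $\Omega$ with the family $f_w(x)=f(x_w+\eta^nx)$. Let $\cL$ be the operator $\cT$ acting on
\[
\cX=\bigoplus_{w\in\cD^n}\cO_\varrho .
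\]
For $v\in\cD^{n-1}$ and $b\in\cD$, we have
\[
(\cL f)_{vb}(x)=\eta^{1/2}\sum_{a\in\cD}c_ae^{i\nu y_ax_v}\,e^{i\theta y_a(x_b+\eta x)}f_{av}(x_b+\eta x).
\]
In other words,
\begin{equation}\label{eq:block}
\cL=\eta^{1/2}\Bigl(\bigoplus_{v\in\cD^{n-1}}G\Bigr)W .
\end{equation}
Here $W$ is the unitary operator given by $(Wf)_{va}=c_ae^{i\nu y_ax_v}f_{av}$, and $G$ acts on $\cO_\varrho^{\cD}$ by
\begin{equation}\label{eq:G}
(Gf)_b(x)=\sum_{a\in\cD}e^{i\theta y_a(x_b+\eta x)}f_a(x_b+\eta x).
\end{equation}

If $|x|\le2\varrho$, then $|x_b+\eta x|\le3$. So $G$ is uniformly bounded as a map into $\cO_{2\varrho}^{\cD}$. Keeping $k$ terms of each Taylor series, we approximate $\cL$ within $C2^{-k}$ by an operator of rank at most $kq^n$. Hence
\begin{equation}\label{eq:singular}
s_j(\cL)\le C2^{-j/q^n},\qquad\text{where}\quad q^n=(N/t)^\delta\asymp N^\delta .
\end{equation}

\begin{proposition}\label{pro:reduction}
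If $M_N$ is given by an opening for $B$ with trapped set $K(\cD,m)$, then $M_N\sim\cL$.
\end{proposition}

\begin{proof}
Fix $\varphi\in C_c^\infty(-4,4)$ with $\varphi=1$ on $[-3,3]$. We also write $\varphi$ for multiplication by $\varphi(x)$, and $\varphi(\hat y)$ for the Fourier multiplier that multiplies $e^{i\nu yx}$ by $\varphi(y)$. Put
\[
E=\varphi(\hat y)\,\varphi,\qquad
\varphi_1(x)=\sum_{a\in\cD}\varphi\Bigl(\frac{x-x_a}\eta\Bigr),\qquad
M'=U_N\Sigma\,\varphi_1E .
\]
The map $E$ is tempered from $\cH_N$ to $L^2(\R)$.

\emph{Step 1: $M_N\sim M'$.} On $\cH_N$ we have $\Sigma\varphi_1E=\sum_\gamma\tau_\gamma\varphi_1E\tau_\gamma^{-1}$. This is the quantisation of the periodised Weyl symbol of $\varphi_1E$. That Weyl symbol is bounded in $\mathscr S(\R^2)$. Up to negligible and rapidly decaying errors, it equals $1$ near $X\times Y$ and $0$ outside $V$. By Lemma~\ref{lem:separation}, its periodisation isolates $K(\cD,m)$, and Lemma~\ref{lem:cutoff} gives $M_N\sim M'$.

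Since $U_N\Sigma=\Sigma\tau_{-a}\widehat B$ for each $a$, we can treat the terms of $\varphi_1$ one at a time, and we get the exact formula
\begin{equation}\label{eq:Mprime}
M'=\Sigma\,\varphi\,\cT E .
\end{equation}

\emph{Step 2: periodisation creates no overlaps.} Let $\mathcal P\subset L^2(\R)$ be the space of functions whose Fourier transform is supported in $[-2\nu,2\nu]$. The operator $\cT$ preserves $\mathcal P$ and has norm at most $q$ on it, and $\cT E$ is a tempered map from $\cH_N$ to $\mathcal P$.

Let $g$ be either a unit vector in $\mathcal P$, or a function
\[
g(x)=\cT^nf(x)=\eta^{n/2}\sum_{w\in\cD^n}c_we^{i\nu y_wx}f_w(x),\qquad|x|<5,
\]
where $f$ is a unit vector in $\cX$. Here $|c_w|=1$ and $|y_w|\le2$. All estimates in this step are uniform in $g$.

Let $\psi$ range over a bounded set of smooth functions supported in $\supp\varphi$. Then, for every $k$,
\begin{equation}\label{eq:decay}
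|\widehat{\psi g}(\nu y)|\le C_k(N|y|)^{-k}\qquad\text{for }|y|\ge3 .
\end{equation}
In the first case this follows from the rapid decay of $\widehat\psi$. In the second case it follows from Cauchy's estimates for $f_w$ and integration by parts.

Now write
\[
E\Sigma\varphi g=\sum_\gamma\varphi(\hat y)\,\tau_\gamma(\psi_\gamma g),\qquad
\psi_\gamma(x)=\varphi(x+\gamma_x)\varphi(x).
\]
Only the terms with $|\gamma_x|\le8$ can be non-zero. If $\gamma\ne0$ is such a vector, then $|\gamma_y|\ge125$ by Lemma~\ref{lem:separation}. Since $\tau_\gamma$ shifts frequencies by $\nu\gamma_y$, the estimate \eqref{eq:decay} shows that its term is $O((N|\gamma_y|)^{-k})$ for every $k$, in every Sobolev norm. The sum of these terms is negligible. Applying \eqref{eq:decay} also to the term $\gamma=0$, we get
\begin{equation}\label{eq:nooverlap}
E\Sigma\varphi g\equiv\varphi^2g\qquad\text{in every Sobolev norm.}
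\end{equation}

This has two consequences. First, $\varphi\cT\varphi^2=\varphi\cT$, since $x_a+\eta\supp\varphi\subset[-3,3]$. So \eqref{eq:Mprime} gives
\begin{equation}\label{eq:first}
M'\,\Sigma\varphi g\equiv\Sigma\varphi\,\cT g .
\end{equation}
Second, consider the disc with centre $x_w$ and radius $2\eta^{n-1}$. Since $\nu\eta^{n-1}=\theta$ is bounded, both $g$ and the band-limited function $E\Sigma\varphi g$ are holomorphic and tempered on this disc. By \eqref{eq:nooverlap}, their difference is negligible on the real diameter. By the two-constants theorem, it is negligible on the concentric disc of radius $\eta^{n-1}\ge\varrho\eta^n$. Hence
\begin{equation}\label{eq:second}
(E\Sigma\varphi g)|_\Omega\equiv g|_\Omega\qquad\text{in }\cX .
\end{equation}

\emph{Step 3: $M'\sim\cL$.} Define the tempered operators
\[
Jf=\Sigma\varphi\,\cT^nf,\qquad Rv=(\cT Ev)|_\Omega .
\]
The relation \eqref{eq:first} with $g=\cT^nf$ says that $M'J\equiv J\cL$. Using \eqref{eq:Mprime}, and then \eqref{eq:first} $n$ times on $\mathcal P$, we get
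\[
(M')^{n+1}\equiv\Sigma\varphi\,\cT^{n+1}E=JR .
\]
By \eqref{eq:second} we have $R\,\Sigma\varphi g\equiv\cL(g|_\Omega)$. For $g=\cT Ev$ this gives $RM'\equiv\cL R$, and for $g=\cT^nf$ it gives $RJ\equiv\cL^{n+1}$.
\end{proof}

In particular, we recover the upper bound of \cite{NSZ} for these maps. Take $\varrho=5$, and choose $n$ such that $\eta<t\le1$. Then Proposition~\ref{pro:reduction}, the estimate \eqref{eq:singular} and Lemma~\ref{lem:count}(b) give
\begin{equation}\label{eq:upper}
\cN(M_N,r)=O(N^\delta)\qquad\text{for every }r>0 .
\end{equation}

\section{The proof of Theorem~\ref{the:band}}\label{sec:band}

We split each copy of $\cO_\varrho$ orthogonally into the constants and the functions that vanish at $0$. The operator $W$ preserves the resulting splitting of $\cX$. By \eqref{eq:G}, the upper left block of $G$ is the matrix $(e^{i\theta x_by_a})_{b,a}$, which is $F=F(t)$. If $F$ is invertible, then
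\[
G=\begin{pmatrix}F&G_{01}\\G_{10}&G_{11}\end{pmatrix}
=\begin{pmatrix}1&0\\P&1\end{pmatrix}
\begin{pmatrix}F&0\\0&S\end{pmatrix}
\begin{pmatrix}1&Q\\0&1\end{pmatrix},
\]
where
\[
P=G_{10}F^{-1},\qquad Q=F^{-1}G_{01},\qquad S=G_{11}-G_{10}Q .
\]
Let $\sigma=\|F^{-1}\|^{-1}$ be the smallest singular value of $F$. The next lemma is a version of the usual cone criterion for a dominated splitting.

\begin{lemma}\label{lem:gap}
Let $0<\eps\le1/12$ and $\alpha>0$. Suppose that $F$ is invertible and that
\begin{equation}\label{eq:domination}
\|Q\|\le\alpha,\qquad\|P\|\le\eps^2/\alpha,\qquad\|S\|\le\eps\sigma .
\end{equation}
Then $\eta^{-1/2}\cL$ has exactly $q^n$ eigenvalues outside each of the circles $|z|=2\eps\sigma$ and $|z|=(1-6\eps)\sigma$, and none outside the circle $|z|=(1+3\eps)\|F\|$. On all three circles its resolvent is bounded by $C(\eps,\alpha)/\sigma$.
\end{lemma}

\begin{proof}
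Conjugation by $\mathrm{diag}(1,\alpha/\eps)$ does not change $F$, $S$ or $W$, and after it we have $\|P\|,\|Q\|\le\eps$. By \eqref{eq:block} we can write $\eta^{-1/2}\cL=T_1DT_2W$, where $T_1$, $D$ and $T_2$ are direct sums of the three factors of $G$. This operator has norm at most $(1+\eps)^2\|F\|$, which proves the claims about the third circle.

Let $2\eps\sigma\le|z|\le(1-6\eps)\sigma$. We have
\[
z-T_1DT_2W=T_1\bigl(zT_1^{-1}W^{-1}T_2^{-1}-D\bigr)T_2W .
\]
The operator in parentheses differs from $zW^{-1}-D$ by at most $3\eps|z|$ in norm. The latter operator is block diagonal, and
\[
\|(zW^{-1}-D)^{-1}\|\le\max\Bigl\{\frac1{\sigma-|z|},\frac1{|z|-\eps\sigma}\Bigr\}\le\frac1{6\eps|z|}.
\]
A Neumann series gives the bound on the resolvent.

The same argument applies if $P$ and $Q$ are multiplied by a number in $[0,1]$. Hence the number of eigenvalues outside the first two circles is the same as for $DW$. The constants form an invariant subspace for $DW$ of dimension $q^n$, on which all eigenvalues have modulus at least $\sigma$. On the complementary invariant subspace, the norm of $DW$ is at most $\eps\sigma$.
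\end{proof}

We first verify \eqref{eq:domination} for $\theta\ge1$. It is important that the constants do not depend on the number of digits.

\begin{lemma}\label{lem:large}
Let $\theta\ge1$, $\varrho=5$ and $0<\eps\le1/12$. Suppose that $\|F\|\,\|F^{-1}\|\le\varkappa$ and $150\,\theta\eta\varkappa^2\le\eps^2$. Then \eqref{eq:domination} holds with $\alpha=5\varkappa$.
\end{lemma}

\begin{proof}
Write $f=\sum_jf^{(j)}x^j$, where $f^{(j)}\in\mathbb C^{\cD}$ has Euclidean norm at most $5^{-j}\|f\|$. By \eqref{eq:G},
\[
Gf(x)=\sum_{j\ge0}\mathrm{diag}\bigl((x_b+\eta x)^j\bigr)\,F\,\mathrm{diag}\bigl(e^{i\theta\eta y_ax}\bigr)f^{(j)} .
\]
For $|x|\le1/(\theta\eta)$ we have $|x_b+\eta x|\le2$, and so
\[
|Gf(x)|\le3\|F\|\,\|f\|\sum_{j\ge0}(2/5)^j=5\|F\|\,\|f\| .
\]
Parseval's identity on the circle of radius $1/(\theta\eta)$ now gives
\[
\|G_{01}\|\le5\|F\|,\qquad\|G_{10}\|,\|G_{11}\|\le25\,\theta\eta\|F\| .
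\]
Hence $\|Q\|\le5\varkappa$ and $\|P\|\le25\,\theta\eta\varkappa$, and also
\[
\|S\|/\sigma\le25\,\theta\eta\varkappa(1+5\varkappa)\le\eps^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:band}]
Put $\eps'=\eps/12$. We choose the digits so that $F$ is close to a multiple of a unitary matrix.

The numbers $k_j=(\beta^j-\beta^{-j})/\Delta$ satisfy $k_0=0$, $k_1=1$ and $k_{j+1}=(\tr A)k_j-k_{j-1}$. They are integers, consecutive ones are coprime, and $k_i$ divides $k_{ij}$. Moreover,
\[
k_j\beta^{-1}-k_{j-1}=\beta^{-j}\le\frac1{\Delta k_j}.
\]
Fix $i$ so large that $\kappa=k_i$ satisfies $\exp(4\pi/(\Delta\kappa))<1+\eps'$. Given a large $m$, put
\[
j=\Bigl\lfloor\frac{\delta_0m}{2i}\Bigr\rfloor,\qquad p=k_{ij}/\kappa,\qquad p'=k_{ij-1}.
\]
Then $p$ and $p'$ are coprime, and
\[
\kappa\beta^{-1}=\frac{p'}p+\xi,\qquad|\xi|\le\frac1{\Delta\kappa p^2}.
\]

Let $\cD=\{0,\ldots,p-1\}^2$ in the standard coordinates of $\Z^2$. Then $q=p^2$, and we can take $H$ to be a fixed multiple of $p$. As $m\to\infty$, the number $q$ stays comparable to $\Lambda^{\delta_0}$. Hence $\delta\to\delta_0$ and $H^2\eta\to0$, so \eqref{eq:standing} holds for large $m$.

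At $t=\kappa\Delta$, the identity \eqref{eq:bilinear} gives
\[
F_{ba}=e\bigl(\kappa\beta^{-1}\omega(b,a)\bigr)=e\bigl(p'\omega(b,a)/p\bigr)\,e\bigl(\xi\,\omega(b,a)\bigr).
\]
Let $F_0$ be the matrix given by the first factor. By orthogonality of characters, $F_0/p$ is unitary. Entrywise multiplication by $\omega(b,a)=b_1a_2-b_2a_1$ increases the operator norm by a factor of at most $2p^2$, since each of the two terms acts by diagonal matrices on the left and on the right. Expanding the second factor in a power series, we get
\[
\|F-F_0\|\le p\bigl(\exp(4\pi|\xi|p^2)-1\bigr)<\eps'p .
\]
By continuity, $\|F(t)-F_0\|<\eps'p$ for all $t$ in a compact interval $I\subset[\kappa\Delta,2\kappa\Delta]$ of positive length. For $t\in I$, the singular values of $F$ lie between $(1-\eps')\sqrt q$ and $(1+\eps')\sqrt q$.

Let $N\in\Lambda^nI$. Since $\Delta H^2\ge1$ by \eqref{eq:liouville}, we have $1\le\theta\le4\pi\kappa\Delta H^2$. If $m$ is large, then Lemma~\ref{lem:large} applies with $\varkappa=2$ and with $\eps'$ in place of $\eps$. By Proposition~\ref{pro:reduction} and Lemma~\ref{lem:count}(a), the three counts in Lemma~\ref{lem:gap} hold for $\eta^{-1/2}M_N$ when $n$ is large. The statement about the annulus follows, since
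\[
(1-6\eps')(1-\eps')\ge1-\eps,\quad(1+3\eps')(1+\eps')\le1+\eps,\quad2\eps'(1+\eps')\le\eps .
\]
The intervals $\Lambda^nI$ form a geometric sequence, so the integers in them have positive lower density. The last claim follows from $q^n\asymp N^\delta$ and \eqref{eq:upper}.
\end{proof}

\section{Proofs of Theorems~\ref{the:thin} and \ref{the:all}}\label{sec:thin}

In this section $\cD$ is fixed. To reach every $N$, we must let $\theta$ vary by a factor of $\Lambda$. We therefore have to treat small values of $\theta$, for which $F$ is almost singular.

Enumerate the digits as $1,\ldots,q$, and put $\zeta_b=\theta x_b$. Let $\Phi(\theta)$ be the matrix whose entry $(j,a)$ is the divided difference of $\zeta\mapsto e^{iy_a\zeta}$ at $\zeta_1,\ldots,\zeta_j$. For $\theta>0$, it is obtained from $F$ by invertible row operations. It extends continuously to $\theta=0$, where its entries are $(iy_a)^{j-1}/(j-1)!$. The numbers $y_a$ are distinct, so $\Phi(0)$ is invertible.

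It follows that the entire function $\det F(t)$ is non-zero for small $t>0$. This function does not depend on $H$, whereas $\theta=2\pi H^2t$. We can therefore fix $H$ so large that $\Phi(\theta)$ is invertible for all $\theta\in[0,1]$.

\begin{lemma}\label{lem:small}
There is a constant $C_1$, independent of $m$, such that if $5\eta\le\theta\le1$ and $\varrho=5/\theta$, then
\[
\sigma\ge\theta^{q-1}/C_1,\qquad\|Q\|\le C_1,\qquad\|P\|\le C_1\eta/\theta,\qquad\|S\|\le C_1\eta\,\theta^{q-1}.
\]
\end{lemma}

\begin{proof}
The constants below depend only on the numbers $x_a$ and $y_a$. Let $\mathcal E$ be the span of the functions $e^{iy_a\zeta}$. The matrix $F$ maps the coefficients of an element of $\mathcal E$ to its values at the nodes $\zeta_b$, and $\Phi(\theta)$ maps them to its divided differences. The inverse of $\Phi(\theta)$ is bounded on $[0,1]$.

We use two consequences of Hermite's integral formula. Let $g$ be holomorphic and bounded by $1$ on $|\zeta|\le4$. Then its divided differences at the nodes are bounded by a constant. Moreover, its Lagrange polynomial $g_0$ at the nodes satisfies
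\begin{equation}\label{eq:hermite}
|g(\zeta)-g_0(\zeta)|\le C\prod_b|\zeta-\zeta_b|\qquad\text{for }|\zeta|\le3 .
\end{equation}

We first estimate $\sigma$ and $P$. Let $\xi\in\mathbb C^{\cD}$ be a unit vector, and let $g\in\mathcal E$ have the values $\xi_b$ at the nodes. Its divided differences are $O(\theta^{1-q})$, and hence so are its coefficients. This proves the bound on $\sigma$. For $|x|\le3$, the polynomial $g_0(\theta x)$ is bounded, since it has the values $\xi_b$ at the fixed points $x_b$. By \eqref{eq:hermite}, we have $g(\theta x)-g_0(\theta x)=O(\theta^{1-q}\theta^q)$ on the same disc. So the derivative of $x\mapsto g(\theta x)$ is bounded for $|x|\le2$. Therefore
\[
(P\xi)_b(x)=g\bigl(\theta(x_b+\eta x)\bigr)-g(\theta x_b)=O(\eta\varrho)\qquad\text{for }|x|\le\varrho,
\]
which proves the bound on $P$.

We now estimate $Q$ and $S$. Let $f\in\cO_\varrho^{\cD}$ be a unit vector with $f(0)=0$. By the choice of $\varrho$, the function
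\[
\phi(\zeta)=\sum_ae^{iy_a\zeta}f_a(\zeta/\theta)
\]
is bounded by a constant on $|\zeta|\le4$. The vector $Qf$ consists of the coefficients of the function $\phi_1\in\mathcal E$ that agrees with $\phi$ at the nodes. The two functions have the same divided differences there, so $\|Q\|\le C$. Finally,
\[
(Sf)_b(x)=(\phi-\phi_1)(\zeta_b+\theta\eta x).
\]
For $|x|\le\varrho$, the argument lies within $5\eta$ of $\zeta_b$ and within $3\theta$ of the other nodes. The Lagrange polynomial of $\phi-\phi_1$ is zero, so \eqref{eq:hermite} gives $\|S\|\le C\eta\,\theta^{q-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:thin}]
The upper bound is \eqref{eq:upper}. For the lower bound, put $\eps_0=1/12$, and fix $\Theta$ such that
\[
\Theta\ge C_1^2/\eps_0^2,\qquad10/\Theta<\min_{a\ne b}|x_a-x_b| .
\]
This choice does not depend on $m$, and $\Theta>5$. For each large $N$, let $n$ be the integer for which $\Theta\eta<\theta\le\Theta$. There are two cases.

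\begin{enumerate}
\item[(i)] Suppose that $\theta\le1$. We take $\varrho=5/\theta$, which satisfies \eqref{eq:radius}. By Lemma~\ref{lem:small}, we have $\|P\|\le\eps_0^2/C_1$ and $\|S\|\le C_1^2\eta\sigma$. If $m$ is large, then \eqref{eq:domination} holds with $\eps_0$ and $\alpha=C_1$. Moreover, $\sigma\ge\eta^{q-1}/C_1$.

\item[(ii)] Suppose that $\theta>1$. The determinant of $F$ has finitely many zeros $\theta_1,\ldots,\theta_k$ in $[1,\Theta]$. Fix a small $\eps'>0$, and discard those $N$ for which $|\theta/\theta_i-1|<\eps'$ for some $i$. For the remaining $N$, the number $\sigma$ has a positive lower bound independent of $m$, and $\|F\|\le q$. We take $\varrho=5$. If $m$ is large, then Lemma~\ref{lem:large} gives \eqref{eq:domination} with $\eps_0$ and a fixed $\alpha$.
\end{enumerate}

The discarded integers lie in $k$ geometric sequences of intervals, with ratio $\Lambda\ge1000$ and relative length $2\eps'$. Their upper density is at most $5k\eps'$, which is less than $\eps$ if $\eps'$ is small. If $\det F(t)$ has no positive zero, then nothing is discarded.

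For the remaining $N$, put $r_N=\frac12\eta^{1/2}\sigma$. These radii lie in a compact subset of $(0,\infty)$, and Lemma~\ref{lem:gap} gives
\begin{equation}\label{eq:model}
\cN(\cL,r_N)=q^n,\qquad\sup_{|z|=r_N}\|(z-\cL)^{-1}\|=O(1).
\end{equation}
By Proposition~\ref{pro:reduction} and Lemma~\ref{lem:count}(a), we have $\cN(M_N,r_N)=q^n\asymp N^\delta$ when $N$ is large. The theorem follows, with $r_0=\inf r_N$.
\end{proof}

For three digits in general position, the determinant has no positive zero.

\begin{lemma}\label{lem:three}
If $\cD$ consists of three points that are not on a line, then $\det F(t)\ne0$ for all $t>0$.
\end{lemma}

\begin{proof}
A translation of $\cD$ multiplies $F$ on both sides by diagonal unitary matrices. We may therefore assume that $\cD=\{0,a,b\}$ with $\omega(a,b)\ne0$. Put $\lambda=-t/\Delta$ and
\[
l_1=\Delta a_ua_s,\qquad l_2=\Delta b_ub_s,\qquad\mu_1=\Delta a_ub_s,\qquad\mu_2=\Delta b_ua_s .
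\]
By \eqref{eq:liouville}, the numbers $l_1$, $l_2$ and
\[
l_3=l_1+l_2-\mu_1-\mu_2=\Delta(a-b)_u(a-b)_s
\]
are non-zero integers. By \eqref{eq:bilinear}, the number $\mu_1$ is a quadratic irrational.

Suppose that $\det F(t)=0$. This means that
\begin{equation}\label{eq:det}
\bigl(e(\lambda l_1)-1\bigr)\bigl(e(\lambda l_2)-1\bigr)=\bigl(e(\lambda\mu_1)-1\bigr)\bigl(e(\lambda\mu_2)-1\bigr).
\end{equation}
If the left side is zero, then $\lambda$ is rational. Otherwise, the two sides have the arguments $\pi\lambda(l_1+l_2)$ and $\pi\lambda(\mu_1+\mu_2)$ modulo $\pi$. Then $\lambda l_3\in\Z$, and again $\lambda$ is rational.

Hence the left side of \eqref{eq:det} is an algebraic number $c$, and $c'=e(\lambda(\mu_1+\mu_2))$ is a root of unity. The number $z=e(\lambda\mu_1)$ satisfies $(z-1)(c'-z)=cz$, so it is algebraic. But $z$ is a value of $(-1)^{2\lambda\mu_1}$, where the exponent is algebraic and irrational. By the Gelfond--Schneider theorem \cite[Chapter~2]{Ba}, every such value is transcendental. This is a contradiction.
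\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:all}]
In the standard coordinates of $\Z^2$, let
\[
\cD=\{(1,0),(2,0),(0,3)\}.
\]
These points are non-zero and not on a line. They lie in different $A$-orbits, since the greatest common divisors of their entries are different. Let $m$ be large, and put
\[
K_0=K(\cD,m),\qquad K=\bigcup_{j=0}^{m-1}A^jK_0 .
\]
Then $K$ is $A$-invariant and has dimension $2\delta$.

We claim that the union is disjoint. If not, then $K_0$ meets $A^jK_0$ for some $1\le j\le m/2$, since $A^mK_0=K_0$. So there are points $z$ and $z'$ of the form \eqref{eq:K} such that $\gamma=z-A^jz'$ lies in $\Z^2$. With constants independent of $m$, we have $\gamma_u=O(\eta^{1/2})$ and $\gamma_s=O(1)$. By \eqref{eq:liouville}, this forces $\gamma=0$ when $m$ is large. Comparing the $s$-coordinates, we get
\[
b_s-\beta^{-j}b'_s=O(\eta)
\]
for some digits $b$ and $b'$. The left side is never zero, because $b\ne A^jb'$, and it tends to $b_s\ne0$ as $j\to\infty$. It is therefore bounded away from zero, which is a contradiction for large $m$.

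We can now choose $\chi_0\in C^\infty(\T^2)$, equal to $1$ near $K_0$ and supported in the projection of $V$, such that the sets $Z_j=A^j\supp\chi_0$ satisfy
\begin{equation}\label{eq:disjoint}
Z_i\cap(Z_j\cup BZ_j)=\emptyset\qquad\text{for distinct }i,j\in\{0,\ldots,m-1\}.
\end{equation}
Put $\widetilde\chi=\sum_{j=0}^{m-1}\chi_0\circ A^{-j}$. A $B$-orbit in $\supp\widetilde\chi$ stays in a single $Z_j$, and so it lies in $A^jK_0$ by Lemma~\ref{lem:separation}. Hence $\widetilde\chi$ is an opening with trapped set $K$, both for $A$ and for $B$.

Let $U_N$ now denote the quantisation of $A$, so that $U_N^m$ quantises $B$. Let $\chi$ be any opening for $A$ with trapped set $K$, and let $M_N=U_N\Op_N(\chi)$. Then
\[
M_N^m=U_N^m\Op_N(\chi\circ A^{m-1})\cdots\Op_N(\chi).
\]
The symbol of the product of the last $m$ factors isolates $K$ for $B$. By Lemma~\ref{lem:cutoff},
\[
M_N^m\sim U_N^m\Op_N(\widetilde\chi)=\sum_{j=0}^{m-1}L_j,\qquad
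L_j=U_N^j\bigl(U_N^m\Op_N(\chi_0)\bigr)U_N^{-j}.
\]
By \eqref{eq:disjoint}, the product $L_iL_j$ is negligible for $i\ne j$. Hence $\sum_jL_j\sim\bigoplus_jL_j$, with $J(v_j)_j=\sum_jL_jv_j$, $Rv=(L_jv)_j$ and $\ell=2$. Each $L_j$ is unitarily conjugate to $L_0$, so Proposition~\ref{pro:reduction} gives
\[
M_N^m\sim\cL^{\oplus m}.
\]

Choose $n$, $\varrho$ and $r_N$ as in the proof of Theorem~\ref{the:thin}. By Lemma~\ref{lem:three}, the conclusion \eqref{eq:model} holds for all large $N$. Lemma~\ref{lem:count}(a) gives
\[
\cN\bigl(M_N,r_N^{1/m}\bigr)=\cN(M_N^m,r_N)=m\,3^n\asymp N^\delta .
\]
This proves the lower bound, with $r_0=\inf r_N^{1/m}$. The upper bound follows from \eqref{eq:singular} and Lemma~\ref{lem:count}(b).
\end{proof}

\section{Examples}

The first example shows that the relation $\asymp$ in the fractal Weyl law cannot in general be improved to an asymptotic formula with a constant.

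\begin{example}
Take $\cD$ and $I$ from Theorem~\ref{the:band}, and let $r=\frac12\sqrt{q/\Lambda}$. For large $N\in\Lambda^nI$ we have
\[
\frac{\cN(M_N,r)}{N^\delta}=\frac{q^n}{N^\delta}=(N\Lambda^{-n})^{-\delta}.
\]
Every number $t^{-\delta}$ with $t\in I$ is thus a limit point of this ratio, and the ratio does not converge.
\end{example}

The second example shows a limitation of our method.

\begin{example}
Let $\cD=\{0,a\}$. Then $\det F(t)=e(-t\,a_ua_s)-1$, which vanishes when $t\,a_ua_s$ is an integer. The proof of Theorem~\ref{the:thin} excludes those $N$ for which $N\Lambda^{-n}$ is close to one of the first few positive zeros. We do not know whether the lower bound holds for these $N$. For Walsh models, a singular matrix in the corresponding position can make the law fail \cite{NZ,No}.
\end{example}

\end{document}
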